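\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,tikz-cd,hyperref}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cnstr}[thm]{Construction}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Cmu}{\mathbb{CP}^{\infty}_{\mu_p}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\spoke}{\Yright}
\newcommand{\Hh}{\widehat{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bd}{\bar{\delta}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\gr}{\mathrm{gr}}
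\newcommand{\eu}{\mathrm{eu}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ps}[1]{\llbracket #1 \rrbracket}

\begin{document}

\title{Odd primary Real orientations at all heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Lubin--Tate theory with a nontrivial $C_p$-action is $\mu_p$-orientable. This answers a question of Hahn, Senger and Wilson, who treated the Honda formal group of height $p-1$. At height $n(p-1)$, the orientation produces classes $v_1^{\mu_p},\dots,v_n^{\mu_p}$ that generate the homotopy ring. For odd $p$, we deduce that every finite subgroup of the Morava stabilizer group acts linearly in suitable coordinates, and we determine all differentials in the $C_p$-homotopy fixed point spectral sequence. It follows that these theories are homotopically even only for $n\le 2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

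Complex conjugation makes $\CP^\infty$ into a $C_2$-space with bottom cell $S^\rho$, and a Real orientation of a $C_2$-ring spectrum extends the unit over this space. Hahn and Shi \cite{HS} proved that Lubin--Tate theories at the prime $2$ are Real oriented, and used this to compute their $C_2$-homotopy fixed points. Hahn, Senger and Wilson proposed the following notion for odd primes.

\begin{dfn}[\cite{HSW}]
Let $\Cmu$ be the fiber of the multiplication $(\CP^\infty)^{p}\to\CP^\infty$, where $C_p$ permutes the factors of the source. Let $S^{\spoke}$ be the cofiber of $C_{p+}\to S^0$. There is a natural map $S^{1+\spoke}\to\Cmu$, which is an isomorphism on $H_2$. A \emph{$\mu_p$-orientation} of a $C_p$-ring spectrum $R$ is a map
\[\Sigma^\infty\Cmu\to\Sigma^{1+\spoke}R\]
whose restriction to $S^{1+\spoke}$ is the suspension of the unit.
\end{dfn}

They construct such an orientation for the Lubin--Tate theory of the Honda formal group of height $p-1$, and ask which Lubin--Tate theories have one \cite[Question 1]{HSW}. We give a complete answer.

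\begin{thm}\label{thm:A}
Let $\Gamma$ be a formal group of finite height over a perfect field $k$ of characteristic $p$, and let $C_p$ act on the pair $(k,\Gamma)$. The Borel $C_p$-equivariant Lubin--Tate theory $E(k,\Gamma)$ is $\mu_p$-orientable if and only if the action is nontrivial.
\end{thm}

The essential case is the following one.

\begin{ntn}\label{ntn:main}
Let $h$ be the height of $\Gamma$, and put $E=E(k,\Gamma)$, $E_j=\pi_jE$ and $W=W(k)$. Let $\m\subset E_0$ be the maximal ideal. Unless we say otherwise, the generator $\gamma\in C_p$ fixes $k$ and acts on $\Gamma$ with order $p$. Then $h=n(p-1)$ for an integer $n\geq1$. Fix a unit $u\in E_2$ and put $\delta=\prod_{j=0}^{p-1}\gamma^ju$.
\end{ntn}

The second main result of \cite{HSW} says that one class $v_1^{\mu_p}$ generates $E_*$ at height $p-1$. In Section~\ref{sec:span} we attach to any $\mu_p$-orientation a sequence of maps
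\[v_i^{\mu_p}\colon S^{2p^{i-1}\rho-1-\spoke}\to E,\qquad i\geq 1,\]
beginning with theirs. The span of $v_i^{\mu_p}$, meaning its image on the lowest underlying homotopy group, is generated by the orbit of an element $\lambda_i\in E_{2p^i-2}$ of trace zero. We move these elements to a common degree by setting $w_i=\lambda_i\delta^{-p^{i-1}}\in E_{-2}$.

\begin{thm}\label{thm:B}
For any $\mu_p$-orientation of $E$, the element $w_n$ is a unit, and $E_0$ is the power series ring over $W$ on the $h-1$ elements
\begin{equation}\label{eq:gens}
\frac{\gamma^jw_i}{w_n}\quad(1\le i<n,\ 0\le j\le p-2),\qquad
\frac{\gamma^jw_n}{w_n}-1\quad(1\le j\le p-2).
\end{equation}
In particular, the $\gamma^jw_i$ with $1\le i\le n$ and $0\le j\le p-2$ form a $k$-basis of $E_{-2}/(p,\m^2)$.
\end{thm}

Thus $E_*$ is a completed and localized symmetric algebra on $n$ copies of the reduced regular representation. At odd primes this description extends to all finite subgroups.

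\begin{cor}\label{cor:linear}
Let $p$ be odd, let $\Gamma$ have any finite height $h$, and let $G\subset\mathrm{Aut}_k(\Gamma)$ be finite. There is a $G$-stable free $W$-submodule $D\subset E_{-2}$ with a basis $f_1,\dots,f_h$ such that
\[E_*=W\ps{f_1/f_h,\dots,f_{h-1}/f_h}[f_h^{\pm1}].\]
Hence $E_*$ is $G$-equivariantly a graded completion of $\Sym_W(D)[(\prod_{g\in G}gf_h)^{-1}]$.
\end{cor}

\subsection{Homotopy fixed points and evenness}

The orientation also determines the Tate spectral sequence, whose $\cE_2$-term in bidegree $(s,t)$ is $\Hh^s(C_p;E_t)$. Let $b\in\Hh^2(C_p;\Z)$ be a generator, and define
\[\bd=\delta b^{p-1},\qquad a_i=\Big[\prod_j\gamma^j(uw_i)\Big]\in\Hh^0(C_p;E_0),\qquad \eta_i=[w_i]\in\Hh^{-1}(C_p;E_{-2}).\]
We write $\doteq$ for equality up to a factor in $\F_p^\times$.

\begin{thm}\label{thm:C}
Let $p$ be odd. The Tate spectral sequence of $E$ has
\[\cE_2=k\ps{a_1,\dots,a_{n-1}}[\bd^{\pm1},b^{\pm1}]\otimes\Lambda(\eta_1,\dots,\eta_n),\]
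and $a_n$ is a unit in $k\ps{a_1,\dots,a_{n-1}}$. This power series ring, $\bd$ and the $\eta_i$ consist of permanent cycles. All differentials follow by the Leibniz rule from
\begin{align*}
d_{2p^i-1}\big(b^{-p^{i-1}}\big)&\doteq\eta_i\,\bd^{\,p^{i-1}},\\
d_{2(p-1)(p^i-1)+1}\big(\eta_ib^{-(p-1)p^{i-1}}\big)&\doteq a_i\,\bd^{\,(p-1)p^{i-1}-1}
\end{align*}
for $1\le i\le n$. The spectral sequence vanishes after the last of these.
\end{thm}

This determines the homotopy fixed point spectral sequence (Lemma~\ref{lem:hfpss}).

\begin{cor}\label{cor:period}
Let $p$ be odd. The least positive degree of a unit in $\pi_*E^{hC_p}$ is $2p^{n+1}$. The highest nonzero filtration on the $\cE_\infty$-page for $E^{hC_p}$ is $2(p-1)(p^n-1)$.
\end{cor}

The orientation in \cite{HSW} comes from obstruction theory. A $C_p$-spectrum is called \emph{homotopically even} there if its groups $\pi^e_{2m-1}$, $\pi^{C_p}_{2m\rho-1}$ and $\pi^{C_p}_{2m\rho-2-\spoke}$ vanish for all $m$. Homotopically even rings are orientable, and evenness at height $p-1$ is read off from the Hopkins--Miller computation. That argument cannot prove Theorem~\ref{thm:A}.

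\begin{thm}\label{thm:D}
Let $p$ be odd. Then $E$ is homotopically even if and only if $n\le2$.
\end{thm}

We therefore work in the opposite order. We construct the orientation first, with no knowledge of the action on $E_*$, and derive the computations from it.

\begin{rmk}
Several of these statements have precedents. For $p=2$, Theorem~\ref{thm:A} gives another proof of the Real orientability in \cite{HS}, and a description of $E_*$ like that of Theorem~\ref{thm:B} appears in \cite{BHSZ}. For $n=1$ and the Honda formal group, Theorem~\ref{thm:C} is due to Hopkins and Miller; see \cite{Nave}.

A linear description of $E_*$ as in Corollary~\ref{cor:linear} was conjectured by Hopkins. Hill, Hopkins and Ravenel sketched the $C_p$-spectral sequence at height $n(p-1)$ assuming that conjecture \cite{Hill}, and have announced their computation in talks \cite{Rav}. The shape of the answer in Theorem~\ref{thm:C} should be credited to them. We know of no published proof. The same two families of differentials occur for the spectrum $BP\mathbb{R}$ of Hu, Kriz, Somberg and Zou \cite{HKSZ}. Most recently, the preprint \cite{OAI} establishes a linear model for $C_9$ at $p=3$ and height $6$, conjectured by Belmont and Ray, together with the differentials at that height needed for the Kervaire problem. Our proofs use none of these results.
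\end{rmk}

\subsection{A view to the future}

Three natural problems are not settled here. We do not construct a ring spectrum $BP_{\mu_p}$ that would carry a universal orientation. We do not compute differentials for $C_{p^l}$ with $l>1$. Finally, we do not determine which multiples of the tautological line bundle on $\CP^\infty$ are $E^{hC_p}$-orientable, which is the subject of \cite[Conjecture 1.12]{BC}.

\subsection{Notation and conventions}

\begin{itemize}
\item The spectrum $E(k,\Gamma)$ is an $\mathbb{E}_\infty$-ring, functorially in $(k,\Gamma)$, with formal group the universal deformation of $\Gamma$ \cite{GH,Lurie}.
\item All $C_p$-spectra are Borel. As in \cite{HSW}, we regard $E$ as a cofree genuine spectrum, so nothing is lost. We omit $\Sigma^\infty$, and write $M^t$ for $M^{tC_p}$.
\item We write $\tr$ both for the trace $1+\gamma+\dots+\gamma^{p-1}$ and for the transfer $\pi_*M\to\pi_*M^{hC_p}$. We abbreviate $\Hh^*(C_p;-)$ to $\Hh^*(-)$.
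\item If $R$ is an $\mathbb{E}_\infty$-ring with $C_p$-action, there is an equivariant map $R^{\otimes p}\to R$. So $f\in\pi_{2j}R$ has a norm $N(f)\colon S^{2j\rho}\to R$, with underlying class $\prod_l\gamma^lf$. Here $\rho$ is the real regular representation.
\item The augmentation ideal of $\Z[C_p]$ is $I$. The cofiber sequence
\[S^{-2}\xrightarrow{\ \tr\ }C_{p+}\otimes S^{-2}\to S^{-1-\spoke}\]
identifies $\pi_{-2}S^{-1-\spoke}$ with $\Z[C_p]/(\tr)$. We call its generator $e_0$, and use the same name after suspension.
\end{itemize}

\section{Orientation theory}

In this section we prove Theorem~\ref{thm:A}. The space $\Cmu$ is the circle bundle of a line bundle $L$ on $(\CP^\infty)^p$, and we will obtain the orientation from a Thom class for $L$ whose Euler class is a transfer. Such a class obviously exists after pulling back along $1-\gamma$. The point is that, modulo transfers, this pullback is a finite free extension.

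\subsection{Restriction to the diagonal}

\begin{cnstr}
Regard $K=\CP^\infty$ as a topological abelian group with trivial action. Put $Y=K^p$, and let $X=\Cmu$ be the kernel of the sum map $\sigma\colon Y\to K$. Define $\phi\colon Y\to Y$ by
\[\phi(\ell_0,\dots,\ell_{p-1})=(\ell_0-\ell_1,\ \ell_1-\ell_2,\ \dots,\ \ell_{p-1}-\ell_0).\]
It factors through a map $q\colon Y\to X$. The diagonal $\Delta\colon K\to Y$ satisfies $q\Delta=0$, and on $\pi_2$ these two maps form a short exact sequence $0\to\Z\to\Z[C_p]\to I\to0$. Let $L=\sigma^*\mathcal{O}(1)$. Then $X$ is equivalent to the circle bundle of $L$, and $\phi^*L$ is equivariantly trivial.

Choose a complex orientation $y\in\widetilde E^2(K)$ and put $z=uy$. Let $B=E^{Y_+}$. We index the projections so that $\gamma\,\pr_j^*=\pr_{j+1}^*\gamma$, and put $z_j=\pr_j^*(\gamma^jz)$. Then
\[\pi_*B=E_*\ps{z_0,\dots,z_{p-1}},\qquad \gamma z_j=z_{j+1}.\]
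The product $\nu=z_0\cdots z_{p-1}$ lifts to the class $N(z_0)\in\pi_0B^{hC_p}$, which we also call $\nu$.
\end{cnstr}

Let $\fa\subset\m$ be a $C_p$-stable open ideal such that $C_p$ acts trivially on $A=E_0/\fa$. For example, one may take $\fa=\m$. Let $F$ be the formal group law over $A$ defined by $z$. The reduction $g(z)$ of $\gamma z$ is an automorphism of $F$ lifting the automorphism $\gamma^{\pm1}$ of $\Gamma$. Put
\[P(t)=t-_Fg^{-1}(t),\]
and let $\varepsilon\colon\pi_*B\to(E_*/\fa)\ps{t}$ send every $z_j$ to $t$.

\begin{lem}\label{lem:diag}
We have $\varepsilon(\phi^*f)=(\varepsilon f)(P(t))$ for all $f\in\pi_*B$. Modulo $\m$, the series $P$ vanishes to order exactly $p^n$.
\end{lem}

\begin{proof}
Since $z_j\equiv g^j(\pr_j^*z)$, we have $\varepsilon(\pr_j^*z)=g^{-j}(t)$. Hence
\[\varepsilon(\phi^*z_j)=g^j\big(g^{-j}(t)-_Fg^{-j-1}(t)\big)=P(t),\]
which gives the first claim. The ring $\mathrm{End}_k(\Gamma)$ has no zero divisors, so $\Z[\gamma]\cong\Z[\zeta_p]$. In this ring $p$ is a unit times $(1-\gamma^{\pm1})^{p-1}$. Orders of vanishing multiply under composition, and $[p]$ has order $p^h$. So $P$ has order $p^{h/(p-1)}$.
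\end{proof}

Put $S=\pi_0B/\m=k\ps{z_0,\dots,z_{p-1}}$. Part (2) of the next lemma is closely related to the factoriality theorem of Fossum and Griffith \cite{FG}.

\begin{lem}\label{lem:S}
\begin{enumerate}
\item For every $s$, the map $\varepsilon\colon\Hh^s(S)\to\Hh^s(k\ps t)=k\ps t$ is injective with image $k\ps{t^p}$.
\item Every free $S$-module of rank one with a semilinear $C_p$-action has an invariant generator.
\end{enumerate}
\end{lem}

\begin{proof}
The only monomials fixed by $C_p$ are the powers of $\nu$. So $S$ is the product of $k\ps\nu$ with free $k[C_p]$-modules, which proves (1).

For (2), take a generator $U$ and write $\gamma U=cU$. Then $\prod_j\gamma^jc=1$, so $\varepsilon(c)^p=1$ and $\varepsilon(c)=1$. Write $c=1+c_l+\cdots$ with $c_l$ homogeneous of degree $l\geq1$. Then $\tr(c_l)=0$ and $\varepsilon(c_l)=0$. By (1) with $s=-1$, we have $c_l=(1-\gamma)f$ for some $f$ homogeneous of degree $l$. Replacing $U$ by $(1+f)U$ makes $c\equiv1$ modulo terms of degree $l+1$. These modifications converge.
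\end{proof}

\subsection{Descent modulo transfers}

\begin{lem}\label{lem:transfer}
Let $f\colon M\to M'$ be a map of $C_p$-spectra with even underlying homotopy groups. If $f$ induces an isomorphism on $\Hh^*(\pi_*)$, then it induces isomorphisms
\[\pi_{2j}M^{hC_p}/\tr\cong\pi_{2j}M'^{hC_p}/\tr.\]
\end{lem}

\begin{proof}
The map $M\oplus(C_{p+}\otimes M')\to M'$ is surjective on underlying homotopy. Its fiber $J$ therefore has even homotopy groups, and $\Hh^*(\pi_*J)=0$. The homotopy fixed point spectral sequence of $J$ is concentrated on the zero line and consists of traces. So $\pi_*J^{hC_p}$ is even and consists of transfers. The claim follows from the exact sequence
\[\pi_{2j}J^{hC_p}\to\pi_{2j}M^{hC_p}\oplus\pi_{2j}M'\xrightarrow{(f,\tr)}\pi_{2j}M'^{hC_p}\to0.\qedhere\]
\end{proof}

For an equivariant complex vector bundle $\xi$ on $Y$, let $M(\xi)$ be the $B$-module $E^{\mathrm{Th}(\xi)}$.

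\begin{prop}\label{prop:descent}
The equivariant map
\[\Theta\colon M(\xi)^{\oplus p^n}\to M(\phi^*\xi),\qquad(m_l)\mapsto\sum_{l=0}^{p^n-1}\nu^l\,\phi^*m_l,\]
induces an isomorphism on $\pi_{2j}(-)^{hC_p}/\tr$ for every $j$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:transfer}, it suffices to show that $\pi_{2j}\Theta$ is an isomorphism on Tate cohomology.

First reduce modulo $\m$. By the Thom isomorphism and Lemma~\ref{lem:S}(2), the $S$-module $\pi_{2j}M(\xi)/\m$ is free on an invariant generator $U$. Then $\phi^*U$ is an invariant generator of $\pi_{2j}M(\phi^*\xi)/\m$. By Lemmas~\ref{lem:diag} and~\ref{lem:S}(1), the map on $\Hh^s$ is
\[k\ps{t^p}^{\oplus p^n}\to k\ps{t^p},\qquad(f_l(t^p))\mapsto\sum_lt^{pl}f_l\big(P(t)^p\big).\]
This is bijective, because $P(t)^p$ is a power series of order $p^n$ in $t^p$.

The source and target of $\pi_{2j}\Theta$ are products of copies of $E_0$, so they are flat and $\m$-complete. Each $k[C_p]$-module $\m^l/\m^{l+1}$ has a finite filtration with trivial quotients $k$. By the five lemma, $\pi_{2j}\Theta$ is an isomorphism on Tate cohomology modulo every $\m^l$. The Milnor sequence for the resulting towers of Tate complexes finishes the proof.
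\end{proof}

\subsection{The orientation}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Assume first that we are in the case of Notation~\ref{ntn:main}. There is a cofiber sequence
\[M(L)\xrightarrow{\ \eu\ }B\to E^{X_+},\]
where $\eu$ is restriction to the zero section.

The trivial bundle $\phi^*L$ has a Thom class $U'\in\pi_{-2}M(\phi^*L)^{hC_p}$. By Proposition~\ref{prop:descent}, we can write
\[U'=\sum_l\nu^l\phi^*U_l+\tr(f),\qquad U_l\in\pi_{-2}M(L)^{hC_p}.\]
Restrict the underlying classes to the fiber over the base point and reduce modulo $\m$. The resulting group is $k$ with trivial action, and both $\nu$ and $\tr(f)$ map to zero. So $U=U_0$ is a Thom class for $L$.

The zero section of a trivial line bundle is null, so $\phi^*\eu(U)=0$ in $\pi_{-2}B^{hC_p}$. Proposition~\ref{prop:descent} with $\xi=0$ shows that $\phi^*$ is injective modulo transfers. Hence $\eu(U)=\tr(f')$ for some $f'\in\pi_{-2}B$. This gives a map of cofiber sequences
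\[\begin{tikzcd}
S^{-2}\arrow[r,"\tr"]\arrow[d,"U"']&C_{p+}\otimes S^{-2}\arrow[r]\arrow[d,"f'"]&S^{-1-\spoke}\arrow[d]\\
M(L)\arrow[r,"\eu"]&B\arrow[r]&E^{X_+}.
\end{tikzcd}\]
Project to reduced cochains, extend $E$-linearly, and restrict to the bottom cell. We obtain equivariant $E$-module maps
\[E\otimes S^{-1-\spoke}\xrightarrow{\ \chi\ }E^X\to E\otimes S^{-1-\spoke},\]
whose composite we call $\alpha$.

We claim that $\alpha$ is an equivalence. The linear term of $f'$ modulo $\m$ lies in $\bigoplus_j(E_{-2}/\m)z_j\cong k[C_p]$. Its trace is the linear term of an Euler class of $L$, which is nonzero. It therefore generates this module, since $k[C_p]$ is local. The module surjects onto $\widetilde E^2(S^{1+\spoke})/\m$, because $I\to\Z[C_p]$ is split injective as a map of abelian groups. By Nakayama's lemma $\pi_{-2}\alpha$ is surjective, and hence bijective. This proves the claim. Now $\chi\alpha^{-1}$ is an equivariant section of restriction to the bottom cell, and so defines a $\mu_p$-orientation.

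Suppose next that $C_p$ acts nontrivially on $k$. Some element of $E_0$ then has unit trace, so every $E_0$-module with semilinear action has vanishing Tate cohomology. The restriction $\Sigma^{1+\spoke}E^X\to\Sigma^{1+\spoke}E^{S^{1+\spoke}}$ is surjective on underlying homotopy, and hence on homotopy fixed points. The unit therefore extends.

Finally, suppose that the action is trivial. An orientation would force $p=0$ in $\pi_0\Phi^{C_p}E=\pi_0E^t$, as observed in \cite[\S1]{HSW}. But this ring is obtained from the nonzero finite free $E_0$-algebra $E_0\ps z/([p](z)/z)$ by inverting $z$, which divides $p$. So $p\neq0$ in it.
\end{proof}

\section{The classes $v_i^{\mu_p}$ and their span}\label{sec:span}

From now on we fix a $\mu_p$-orientation $x\colon X\to\Sigma^{1+\spoke}E$. In this section we define the $v_i^{\mu_p}$, relate them to the series $P$, and prove Theorem~\ref{thm:B}.

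\subsection{The classes $v_i^{\mu_p}$ as norms}

Put $R=\tau_{\geq0}E$. Since $X$ and $K$ are simply connected, $x$ and $y$ lift uniquely to $R$.

\begin{cnstr}\label{cnstr:v}
Put $K_m=\CP^m$ and $Y_m=K_m^p$. Let $\beta_m\in\widetilde R_{2m}(K_m)$ be dual to $y^m$. Its norm is a map $N\beta_m\colon S^{2m\rho}\to R\otimes Y_m$. For $m=p^{i-1}$, we define $v_i^{\mu_p}$ to be the composite
\[S^{2m\rho}\xrightarrow{N\beta_m}R\otimes Y_m\xrightarrow{q^*x}\Sigma^{1+\spoke}R,\]
or its adjoint $S^{2m\rho-1-\spoke}\to R$. We let $\lambda_i$ be the image of $e_0$ under the adjoint. For $i=1$ this is the construction by a norm given in \cite[\S6]{HSW}.
\end{cnstr}

Let $x_0\in\widetilde E^2(X)$ be the image of $e_0$ under $x\colon S^{-1-\spoke}\to E^X$. It has trace zero. Write $w_{(m)}\in E_{-2}$ for the coefficient of $\nu^m$ in $q^*x_0\in E_{-2}\ps{z_0,\dots,z_{p-1}}$. The underlying class of $N\beta_m$ is dual to the monomial
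\[\prod_j\pr_j^*(\gamma^jy)^m=(\nu/\delta)^m.\]
Hence $w_i=w_{(p^{i-1})}$.

\begin{lem}\label{lem:series}
Let $\fa\subset\m$ be a $C_p$-stable open ideal such that $C_p$ acts trivially on $E_*/\fa$. There is a series $f(t)=c_1t+\cdots$ over $E_*/\fa$, with $c_1$ a unit, such that
\[\sum_{m\geq1}w_{(m)}t^{pm}=f(P(t)).\]
\end{lem}

\begin{proof}
We compute $\varepsilon(q^*x_0)$ in two ways. The difference $q^*x_0-\sum w_{(m)}\nu^m$ is an element of trace zero in a product of induced modules. It thus lies in the image of $1-\gamma$, which $\varepsilon$ annihilates. This gives the left side.

Next, lift $x_0$ to $\tilde x\in\widetilde E^2(Y)$ and put $f=\varepsilon\tilde x$. Since $q^*x_0=\phi^*\tilde x$, Lemma~\ref{lem:diag} gives the right side. The linear term of $\tilde x$ modulo $\m$ is an element of $k[C_p]$ that maps to the generator $e_0$ of $k[C_p]/(\tr)$. Its augmentation is therefore nonzero, and this augmentation is $c_1$ modulo $\m$.
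\end{proof}

\subsection{The span}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The group $C_p$ acts trivially on $E_*/\m$, which is one-dimensional over $k$ in each even degree. Lemmas~\ref{lem:diag} and~\ref{lem:series} with $\fa=\m$ show that $w_n$ is a unit and that $w_i\equiv0$ modulo $\m$ for $i<n$.

Let $J\subset\m$ be generated by $p$ and the elements \eqref{eq:gens}. Since each $w_i$ has trace zero, $J$ also contains the corresponding elements with $j=p-1$. It follows that $J$ is $C_p$-stable. As $E_0$ is a power series ring over $W$ in $h-1$ variables, it suffices to prove that $J=\m$.

Suppose not. Then $\m/(J+\m^2)$ is a nonzero $k[C_p]$-module, so it has a trivial one-dimensional quotient. We obtain a stable ideal $\fa\supset J$ with $A=E_0/\fa\cong k[\epsilon]/\epsilon^2$. The action on $A$ is trivial. So is the action on $E_*/\fa=A[w_n^{\pm1}]$.

Let $ct^l$ be the lowest nonzero term of $P$ over $A$. We have $l\le p^n$. Since $P$ is a homomorphism, $c\big((t+t')^l-t^l-t'^l\big)=0$, and so $l=p^i$ for some $i$. Comparing lowest terms in Lemma~\ref{lem:series} shows that $i\geq1$ and that $w_i\neq0$ in $E_*/\fa$. By the definition of $J$, this forces $i=n$.

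The reduction map $\mathrm{End}(F)\to\mathrm{End}(\Gamma)$ is injective, by the rigidity of formal groups of finite height \cite{LT}. So $[p]_F$ is the $(p-1)$-fold iterate of $P$, followed by an automorphism. Hence $[p]_F(t)\equiv0$ modulo $t^{p^h}$. But for the universal deformation, the coefficients of $[p](t)$ in degrees below $p^h$ generate $\m$. This contradicts $\fa\neq\m$.
\end{proof}

\subsection{Larger finite subgroups}

\begin{proof}[Proof of Corollary~\ref{cor:linear}]
Put $\overline D=E_{-2}/(p,\m^2)$. If $p\nmid|G|$, put $\Lambda=W[G]$ and $T=E_{-2}$.

Otherwise, the kernel $G_p$ of the action of $G$ on the tangent line of $\Gamma$ is a normal Sylow $p$-subgroup. Its abelian subgroups are cyclic, since $\mathrm{End}_k(\Gamma)$ has no zero divisors. As $p$ is odd, $G_p$ is itself cyclic. Its subgroup $C_p$ is normal in $G$. Let $\tr$ be the trace of $C_p$, and put
\[\Lambda=W[G]/(\tr),\qquad T=\ker(\tr\colon E_{-2}\to E_{-2}).\]

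In both cases $T\to\overline D$ is a surjection of $\Lambda$-modules. In the second case this follows from Theorems~\ref{thm:A} and~\ref{thm:B}.

We claim that $\overline D$ is projective over $\Lambda/p$. This is clear in the first case. In the second, Theorem~\ref{thm:B} shows that $\overline D$ is free over $k[\gamma]/(\gamma-1)^{p-1}$. Choose a generator $g$ of $G_p$ with $\gamma=g^l$, where $l=|G_p|/p$. Then $\gamma-1=(g-1)^l$ on $\overline D$. On a Jordan block of $g$ of size $a$, the kernel of $\gamma-1$ has dimension $\min(a,l)$, so freeness gives $a=(p-1)\min(a,l)$. Since $p>2$, we get $a=(p-1)l$. Thus $\overline D$ is free over $k[G_p]/(\tr)$, and the claim follows by averaging over $G/G_p$.

By lifting idempotents, we find a projective $\Lambda$-module $D$ with $D/p\cong\overline D$. It is free of rank $h$ over $W$. Lift $D\to\overline D$ to a $\Lambda$-linear map $D\to T$. Choose a basis of $D$ in which $f_h$ maps to a unit and the other $f_i$ map into $\m E_{-2}$. Then $p$ and the $f_i/f_h$ with $i<h$ generate $\m$. This gives the stated presentation, and in particular shows that $D\to E_{-2}$ is injective.
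\end{proof}

\section{The Tate spectral sequence}

For the rest of the paper, $p$ is odd. In this section we prove Theorem~\ref{thm:C}.

The spectra $\cT^j=(\tau_{\geq2j}E)^t$ form a filtered $\mathbb{E}_\infty$-ring $\cT$, since the Tate construction is lax symmetric monoidal \cite[Theorem I.3.1]{NS}. We call $j$ the \emph{weight}. The Tate spectral sequence is the spectral sequence of $\cT$. We have $\pi_l\,\gr^j\cT=\Hh^{2j-l}(E_{2j})$, and $d_{2r+1}$ raises weight by $r$.

\subsection{The $\cE_2$-term and its permanent cycles}

\begin{prop}\label{prop:E2}
The $\cE_2$-term is as stated in Theorem~\ref{thm:C}. The norm $E_0\to\Hh^0(E_0)$ has image $k\ps{a_1,\dots,a_{n-1}}$, and $a_n$ is a unit in this ring.
\end{prop}

\begin{proof}
We begin with a standard computation; compare \cite{AF}. Let $A$ be a commutative ring with $C_p$-action, and let $C_p$ permute the variables of $A'=A[e_0,\dots,e_{p-1}]$. Counting orbits of monomials gives $\Hh^*(A')=\Hh^*(A)[N(e_0)]$. Multiplication by $\tr(e_0)$ is injective on $A'$ and zero on Tate cohomology. The connecting map of the resulting short exact sequence sends $[e_0]\in\Hh^{-1}(A'/\tr(e_0))$ to $1$. Hence
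\begin{equation}\label{eq:sym}
\Hh^*\big(A'/\tr(e_0)\big)=\Hh^*(A)[N(e_0)]\{1,[e_0]\}.
\end{equation}

Now let $A$ be the symmetric $W$-algebra on $n$ copies of $W[C_p]/(\tr)$, with generators $w_1,\dots,w_n$. Put $N_i=N(w_i)$ and $A''=A[N_n^{-1}]$. Iterating \eqref{eq:sym}, and noting that odd classes square to zero, we get
\[\Hh^*(A'')=k[N_1/N_n,\dots,N_{n-1}/N_n][N_n^{\pm1},b^{\pm1}]\otimes\Lambda(\eta_1,\dots,\eta_n).\]
By Theorem~\ref{thm:B}, $E_*$ is the degreewise completion of $A''$ at a $C_p$-stable maximal ideal of $A''_0$. The ring $A''_0$ is finite over its Noetherian ring of invariants $O$, and a stable maximal ideal is the only prime above its contraction to $O$. So this completion is a flat base change over $O$, and it commutes with Tate cohomology. The ring $O$ acts through $\Hh^0(A''_0)$, which is $k[N_i/N_n]$ modulo nilpotents. The effect of completion is thus to replace $k[N_i/N_n]$ by $k\ps{N_i/N_n}$.

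The norm $E_0\to\Hh^0(E_0)$ is a continuous ring homomorphism, and it maps $W$ onto $k$. It sends the generators \eqref{eq:gens} to $N_i/N_n$ and to $0$, respectively. Its image is therefore $k\ps{N_i/N_n}$. Finally, $a_n=N(uw_n)$ is a unit in this ring, and we have $a_i=a_nN_i/N_n$ and $\bd=a_nN_n^{-1}b^{p-1}$. This gives the stated generators.
\end{proof}

For $m\geq0$, the maps $S^{2m}\to S^{2m\rho}$ and $S^{2m\rho-1-\spoke}\to S^{2m\rho-1}$ have cofibers built from finitely many free cells. They are thus equivalences on Tate constructions, and the unit gives classes
\[\iota\in\pi_{2m}(S^{2m\rho})^t,\qquad\iota'\in\pi_{2m-1}(S^{2m\rho-1-\spoke})^t.\]
After smashing with $H\Z$, each generates a group $\Hh^0(\Z)=\F_p$. So up to $\F_p^\times$ they become $b^{m(p-1)}$ and $[e_0]b^{m(p-1)}$, respectively.

\begin{lem}\label{lem:cycles}
The elements of $k\ps{a_1,\dots,a_{n-1}}$ and the classes $\bd^{\pm1}$ and $\eta_i$ are permanent cycles.
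\end{lem}

\begin{proof}
Norms of elements of $E_0$ lift to $\pi_0\cT^0$. The map $N(u)\colon S^{2\rho}\to\tau_{\geq2p}E$ sends $\iota$ to a lift of $\bd$, up to $\F_p^\times$. Put $m=p^{i-1}$ and $r=p^i-1$. The source of $v_i^{\mu_p}\colon S^{2m\rho-1-\spoke}\to E$ is $2r$-connective, so this map lifts uniquely to $\tau_{\geq2r}E$. It sends $\iota'$ to a class
\[\bar v_i\in\pi_{2m-1}\cT^r,\]
whose image in $\gr^r\cT$ is $[\lambda_i]b^{m(p-1)}=\eta_i\bd^m$ up to $\F_p^\times$. The lemma now follows from the Leibniz rule.
\end{proof}

\subsection{The differentials on powers of $b$}

The class $q^*x$ vanishes on the diagonal of $Y$, and the Tate construction sees only the diagonal. This forces $\bar v_i$ to be killed, and we can identify the class that kills it.

\begin{prop}\label{prop:first}
Let $i\geq1$, $m=p^{i-1}$ and $r=p^i-1$. There is a class $\zeta\in\pi_{2m}(\cT^0/\cT^r)$ with boundary $\pm\bar v_i$, whose image $\zeta_0\in\pi_{2m}\gr^0\cT$ satisfies $\zeta_0\doteq b^{-m}$. In particular, $b^{-m}$ survives to $\cE_{2r+1}$ and
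\[d_{2r+1}(b^{-m})\doteq\eta_i\bd^m.\]
\end{prop}

\begin{proof}
Since $q\Delta=0$, there is a commutative diagram
\[\begin{tikzcd}
R\otimes K_m\arrow[r,"\Delta"]\arrow[d]&R\otimes Y_m\arrow[d,"q^*x"]&S^{2m\rho}\arrow[l,"N\beta_m"']\arrow[d,"v_i^{\mu_p}"]\\
0\arrow[r]&\Sigma^{1+\spoke}R&\Sigma^{1+\spoke}\tau_{\geq2r}R.\arrow[l]
\end{tikzcd}\]
Let $Q$ be the pullback of the top row. The pullback of the bottom row is $\Sigma^{\spoke}\tau_{<2r}R$. The map $S^0\to S^\spoke$ identifies its Tate construction with $\cT^0/\cT^r$.

The quotient $Y_m/K_m$ is a finite complex, free away from the base point. So $\Delta$ and $Q\to S^{2m\rho}$ are equivalences on Tate constructions, and $\iota$ lifts uniquely to $\pi_{2m}Q^t$. Let
\[\zeta\in\pi_{2m}(\cT^0/\cT^r),\qquad\theta\in\pi_{2m}(R\otimes K_m)^t\]
be the images of this lift. By construction, $\zeta$ has boundary $\pm\bar v_i$, and $\Delta_*\theta=(N\beta_m)_*\iota$.

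To find $\zeta_0$, compose with $R\to H=HE_0$. The bottom row then maps to $0\to\Sigma^2H(E_0\otimes I)\leftarrow0$. The class $x$ becomes the fundamental class of $X=K(I,2)$. So the composite map of rows factors through the row
\[\Sigma^2H\longrightarrow\Sigma^2H(E_0\otimes\Z[C_p])\longleftarrow0,\]
by way of the Chern class $c\in H^2(K_m)$ and the fundamental class of $Y=K(\Z[C_p],2)$. The homotopies involved are unique. Indeed, the spaces of equivariant maps from $K_m$ or $Y_m$ to a $2$-truncated spectrum are discrete, and those from $S^{2m\rho}$ are contractible.

This row also has pullback $\Sigma H(E_0\otimes I)$. Its projection to $\Sigma^2H$ is the connecting map of $0\to\Z\to\Z[C_p]\to I\to0$, tensored with $E_0$. That map is an isomorphism on Tate cohomology, and it is defined over $\Z$. We conclude that
\begin{equation}\label{eq:zeta}
\zeta_0\doteq b^{-1}\langle c,\theta\rangle,
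\end{equation}
where the pairing takes values in $\Hh^*(E_0)$.

It remains to compute this pairing. The class $N(c)$ on $Y_m$ is the Euler class of $\bigoplus_j\pr_j^*\mathcal O(1)$. On the diagonal this bundle is $\mathcal O(1)\otimes\mathbb{C}[C_p]$. In Tate cohomology, where $p=0$, we thus have
\[\Delta^*N(c)=\prod_{j=0}^{p-1}(c+jb)=-b^{p-1}\kappa,\qquad\kappa=c-b^{1-p}c^p.\]
The norm is multiplicative, so $\langle N(c)^j,N\beta_m\rangle=N\langle c^j,\beta_m\rangle$. This is $1$ for $j=m$ and $0$ otherwise. Since $\Delta_*\theta=(N\beta_m)_*\iota$ and $\iota\doteq b^{m(p-1)}$, it follows that
\[\langle\kappa^m,\theta\rangle\doteq1,\qquad\langle\kappa^j,\theta\rangle=0\quad(j\geq1,\ j\neq m).\]
As $c$ is nilpotent, a telescoping sum gives $c=\sum_{l\geq0}b^{1-p^l}\kappa^{p^l}$. Since $m$ is a power of $p$, we obtain $\langle c,\theta\rangle\doteq b^{1-m}$. Now \eqref{eq:zeta} gives $\zeta_0\doteq b^{-m}$.
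\end{proof}

\subsection{The Toda differentials}

The second family follows from the first by a form of Kudo's transgression theorem (compare \cite[\S3]{May}). We prove the form we need with extended powers, a method that goes back to Toda.

\begin{prop}\label{prop:second}
With $m$ and $r$ as above, $\eta_ib^{-(p-1)m}$ survives to $\cE_{2(p-1)r+1}$, and
\[d_{2(p-1)r+1}\big(\eta_ib^{-(p-1)m}\big)\doteq a_i\bd^{\,r-m}.\]
\end{prop}

\begin{proof}
We work $p$-locally. Let $Z$ be the filtered spectrum that is $S^{2m-1}$ in weights $0<j\le r$ and zero in all other weights. Its associated graded is $S^{2m-1}$ in weight $r$ and $S^{2m}$ in weight $0$. The class $\zeta$ defines a filtered map $Z\to\cT$, and hence a map $D_pZ\to\cT$ from the $p$th extended power.

The filtered spectrum $D_pZ$ vanishes in weights $\le0$ and $>pr$, so its spectral sequence converges to zero. Its associated graded is $D_jS^{2m-1}\otimes D_{p-j}S^{2m}$ in weight $jr$. This vanishes for $2\le j\le p-1$, since $\Sigma_j$ has order prime to $p$ and acts by the sign. Three terms remain:
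\begin{itemize}
\item In weight $0$, the spectrum $D_pS^{2m}$, which is $2mp$-connective.
\item In weight $r$, the sphere $S^{2mp-1}$. Its generator maps to $\eta_i\bd^mb^{-(p-1)m}$, up to $\F_p^\times$.
\item In weight $pr$, the spectrum $D_pS^{2m-1}$. Its lowest homotopy group is $\pi_{2mp-2}=\Z/p$.
\end{itemize}
This $\Z/p$ must be hit, and only the sphere in weight $r$ can hit it. Let $\vartheta$ be the power operation defined by a generator of the $\Z/p$. By naturality, $\eta_i\bd^mb^{-(p-1)m}$ survives to $\cE_{2(p-1)r+1}$ and
\begin{equation}\label{eq:kudo}
d_{2(p-1)r+1}\big(\eta_i\bd^mb^{-(p-1)m}\big)\doteq\vartheta\big([\lambda_i]b^{m(p-1)}\big),
\end{equation}
where $\vartheta$ is evaluated in $\gr\,\cT$.

Graded $\mathbb{E}_\infty$-rings whose weight $j$ part is concentrated in degree $2j$ are the same thing as evenly graded commutative rings. So $\vartheta$ is natural for equivariant maps of such rings. Let $A=\Sym_\Z(\Z[C_p]/(\tr))$, with generator $e_0$ in degree $2r$. Consider the equivariant maps
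\[E_*\xleftarrow{\ e_0\mapsto\lambda_i\ }A\xrightarrow{\ e_0\mapsto v\ }\F_p[v],\]
where the action on $\F_p[v]$ is trivial. By \eqref{eq:sym}, we have
\[\vartheta\big([e_0]b^{m(p-1)}\big)=\omega\,N(e_0)b^{(p-1)r}\qquad\text{for some }\omega\in\F_p.\]

To see that $\omega\neq0$, map to $\F_p[v]$. The class $[e_0]b^{m(p-1)}$ becomes $\alpha\cdot f$, where $\alpha$ generates $H^1(C_p;\F_p)$ and $f=vb^{m(p-1)-1}$ has homotopical degree $2m$. In an $\mathbb{E}_\infty$-$\F_p$-algebra, $\vartheta$ is the Dyer--Lashof operation $\beta Q^m$ up to a unit. The Cartan formula and the instability relations \cite[Chapter III, \S1]{BMMS} give
\[\beta Q^m(\alpha f)=\beta Q^0(\alpha)f^p.\]
On the cohomology of a space, $\beta Q^0\doteq\beta P^0$ is the Bockstein. So this class is $bf^p\neq0$, up to a unit, and $\omega\neq0$.

The right side of \eqref{eq:kudo} is therefore $N(\lambda_i)b^{(p-1)r}=a_i\bd^{\,r}$, up to $\F_p^\times$. Dividing by $\bd^m$ finishes the proof.
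\end{proof}

\subsection{The pages}

\begin{ntn}
Put $r_i=2p^i-1$ and $r_i'=2(p-1)(p^i-1)+1$, so that $r_i<r_i'<r_{i+1}$. For $1\le i\le n$, put $\cK_i=k\ps{a_i,\dots,a_{n-1}}[\bd^{\pm1}]$, and put $\cK_{n+1}=0$. Thus $a_i$ is a nonzero divisor in $\cK_i$, and $\cK_i/a_i=\cK_{i+1}$.
\end{ntn}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We show by induction on $i$ that
\[\cE_{r_i}=\cK_i[b^{\pm p^{i-1}}]\otimes\Lambda(\eta_i,\dots,\eta_n).\]
For $i=1$, all generators of $\cE_2$ survive to $\cE_{r_1}$, by Lemma~\ref{lem:cycles} and Proposition~\ref{prop:first}.

Assume the formula for $i$. The same two results determine $d_{r_i}$ on all generators. Its homology is
\[\cK_i[b^{\pm p^i}]\otimes\Lambda(\xi_i,\eta_{i+1},\dots,\eta_n),\qquad\xi_i=\eta_ib^{-(p-1)p^{i-1}}.\]
By Proposition~\ref{prop:first} for $i+1$, the class $b^{-p^i}$ and its inverse survive to $\cE_{r_{i+1}}$. By Proposition~\ref{prop:second}, $\xi_i$ survives to $\cE_{r_i'}$, where it maps to a unit multiple of $a_i$. The homology of $d_{r_i'}$ is therefore
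\[\cK_{i+1}[b^{\pm p^i}]\otimes\Lambda(\eta_{i+1},\dots,\eta_n).\]
All of its generators survive to $\cE_{r_{i+1}}$, which completes the induction. For $i=n$ this page is zero.
\end{proof}

For a set of indices $J$, write $\eta_J=\prod_{l\in J}\eta_l$. The proof identifies the images of the differentials:
\begin{align}
\mathrm{im}\,d_{r_i}&=\cK_i\big\{\eta_Jb^{p^{i-1}j}: \min J=i,\ j\not\equiv1\bmod p\big\},\label{eq:im1}\\
\mathrm{im}\,d_{r_i'}&=a_i\cK_i\big\{\eta_Jb^{p^ij}: J\subset\{i+1,\dots,n\},\ j\in\Z\big\}.\label{eq:im2}
\end{align}

\section{Homotopy fixed points and evenness}

In this section we pass from the Tate spectral sequence to homotopy fixed points, and prove Corollary~\ref{cor:period} and Theorem~\ref{thm:D}.

\begin{lem}\label{lem:hfpss}
A class in the homotopy fixed point spectral sequence of $E$ is a permanent cycle if and only if its image in the Tate spectral sequence is one. For $s\geq0$, the filtration $s$ part of the homotopy fixed point $\cE_\infty$-page, taken modulo traces if $s=0$, has a finite filtration. Its quotients are the filtration $s$ parts of the groups $\mathrm{im}\,d_r$ in \eqref{eq:im1} and \eqref{eq:im2} with $r>s$.
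\end{lem}

\begin{proof}
On $\cE_2$, the comparison map is an isomorphism for $s>0$. For $s=0$ it is onto, and its kernel consists of the traces, which are permanent cycles. By induction on $r$, the two $\cE_r$-pages agree in filtrations $s\geq r$, and the $d_r$ with source in filtration $\geq0$ correspond. So the cycles correspond, and the boundaries in filtration $s$ are those Tate boundaries that come from a $d_r$ with $r\le s$. Every permanent cycle in the Tate spectral sequence is a boundary, by Theorem~\ref{thm:C}. The lemma follows.
\end{proof}

In particular, the homotopy fixed point spectral sequence degenerates at a finite page, and so converges strongly.

\begin{proof}[Proof of Corollary~\ref{cor:period}]
By Lemma~\ref{lem:hfpss}, the $\cE_\infty$-page vanishes in filtrations $s\geq r_n'$. The class $\bd^{\,p^n-1}$ is a nonzero element of $\mathrm{im}\,d_{r_n'}$ in filtration $r_n'-1$. This proves the second claim.

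The unit $\delta^{p^n}\in E_{2p^{n+1}}$ maps to the permanent cycle $\bd^{\,p^n}b^{-(p-1)p^n}$, so it lifts to a unit in $\pi_*E^{hC_p}$. Conversely, a unit in $\pi_lE^{hC_p}$ gives an invertible permanent cycle in $\Hh^0(E_l)$. The differentials are homogeneous for the exterior degree in the $\eta_i$. So the component of exterior degree zero is also a permanent cycle. This component is $f\bd^{\,j}b^{-(p-1)j}$, where $f\in k\ps{a_1,\dots,a_{n-1}}$ is a unit and $l=2pj$. By Theorem~\ref{thm:C}, $p^n$ divides $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
The underlying homotopy of $E$ is even, and the unit $N(u)$ makes $E$ periodic of period $2\rho$. By the cofiber sequence defining $S^{-\spoke}$, it follows that $E$ is homotopically even if and only if $\pi_{-1}E^{hC_p}=0$ and $\pi_{-2}E^{hC_p}$ consists of transfers.

Suppose that $n\geq3$. The class $\eta_1\eta_2\eta_3\bd$ lies in stem $-1$ and filtration $2p-5$. It is a nonzero element of $\mathrm{im}\,d_{r_1}$, and $0<2p-5<r_1$. By Lemma~\ref{lem:hfpss}, $\pi_{-1}E^{hC_p}\neq0$.

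Suppose that $n\le2$. A monomial $\eta_J\bd^{\,l}b^j$ has stem $2l-2j-|J|$ and filtration $s=(2p-2)l+2j-|J|$. Here $|J|\le2$. In stems $-1$ and $-2$ this gives
\[s=2pj-|J|\quad\text{if }|J|=1,2,\qquad s=2pj-2(p-1)\quad\text{if }J=\emptyset.\]
In every case, $s\geq0$ forces $j>0$. For a class in \eqref{eq:im1}, we then have $j\geq2p^{i-1}$ and $J\neq\emptyset$, so $s\geq4p^i-2>r_i$. For a class in \eqref{eq:im2}, we have $j\geq p^i$, so $s\geq2p^{i+1}-2(p-1)>r_i'$. By Lemma~\ref{lem:hfpss}, the $\cE_\infty$-page is zero in stem $-1$, and consists of traces on the zero line in stem $-2$. Hence $E$ is homotopically even.
\end{proof}

\end{document}
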